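\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\tr}{\mathsf{T}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vspan}{Span}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{A cubic Goldreich--Levin algorithm in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
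We give a cubic Goldreich--Levin algorithm all of whose parameters are polynomial. Given query access to a bounded function on $\F_2^n$ that has correlation $\eps$ with a cubic phase, it finds a cubic phase with correlation $\eps^{O(1)}$ in time $\poly(n,1/\eps)$. It makes $n^3\poly(1/\eps)$ queries, which is optimal in~$n$. With the same time and query bounds we obtain:
\begin{itemize}
\item An algorithmic polynomial inverse theorem for the Gowers $U^4$-norm.
\item A decoder and an improper agnostic learner for cubic Reed--Muller codes at every noise rate below $1/2$.
\item A decomposition of any bounded function into $\poly(1/\eps)$ cubic phases and small errors.
\end{itemize}
The main step decodes a linear matrix-valued map from an oracle that is rarely useful, and even then is correct only up to an error of low rank. It rests on a new, algorithmic proof of a subspace covering theorem of Green and Peluse.
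\end{abstract}

\maketitle

\section{Introduction}

The Goldreich--Levin algorithm~\cite{GL} finds the Fourier coefficients of size at least $\eps$ of a bounded function on $\F_2^n$ in time $\poly(n,1/\eps)$. For its uses in cryptography and learning theory, the dependence on $\eps$ matters as much as the dependence on $n$. In those settings the available correlation is often an inverse polynomial in $n$.

Higher-order Fourier analysis replaces characters by polynomial phases. Its inverse theorems say that a bounded function with large Gowers $U^{d+1}$-norm correlates with the phase of a (non-classical) polynomial of degree~$d$~\cite{TZ}. The corresponding algorithmic problem is to find such a polynomial from queries to the function. In coding terms, one wants to decode a Reed--Muller code far beyond its list-decoding radius, where exponentially many codewords may be close to the received word.

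The quadratic case is now well understood. Tulsiani and Wolf~\cite{TW} gave the first algorithm, based on Samorodnitsky's inverse theorem~\cite{Sam}. Its exponential loss in correlation was reduced to a quasi-polynomial one in~\cite{BRTW}. Bri\"et and Castro-Silva~\cite{BC} found a quadratic phase within an additive $\eps$ of the best one, using $n^2\log n\,(1/\eps)^{O(\log(1/\eps))}$ queries; see also~\cite{CBADG}. Arunachalam, Dutt, Grewal and Gupte~\cite{ADGG} then turned the proof of the polynomial Fre\u{\i}man--Ruzsa (PFR) theorem~\cite{GGMT} into an algorithm. This gave correlation $\eps^{O(1)}$ in time $\poly(n,1/\eps)$.

Much less was known for cubics. Kim, Li and Tidor~\cite{KLT} gave an algorithm based on the $U^4$-inverse theorem of Gowers and Mili\'cevi\'c~\cite{GM}. It is polynomial in $n$, but its bounds depend at least exponentially on $1/\eps$. The inverse theorem itself was later proved with quasi-polynomial bounds by Mili\'cevi\'c~\cite{Mil}, and very recently with polynomial bounds by Green and Peluse~\cite{GP}. These two results are existence statements. In this paper we solve the cubic search problem in polynomial time and with a polynomial loss in correlation.

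\subsection{Our results}

Write $e(t)=e^{2\pi it}$. A \emph{non-classical cubic} is a map $P:\F_2^n\to\R/\Z$ whose fourth additive derivatives vanish. It is \emph{classical} if $P=p/2$ for a polynomial $p:\F_2^n\to\F_2$ of degree at most~3, so that $e(P)=(-1)^p$.

\begin{theorem}[Cubic Goldreich--Levin]\label{thm:main}
There are an absolute constant $C$ and a randomized algorithm with the following guarantee. Let $\eps,\delta\in(0,1/2]$, and let $f:\F_2^n\to[-1,1]$ satisfy $|\E_x f(x)e(P(x))|\ge\eps$ for some classical cubic $P$. With probability at least $1-\delta$, the algorithm outputs a classical cubic $Q$ such that
\[
\big|\E_{x\in\F_2^n}f(x)e(Q(x))\big|\ge\eps^C.
\]
It makes at most $n^3\eps^{-C}\log(1/\delta)$ queries to $f$ and runs in time $\poly(n,1/\eps,\log(1/\delta))$. The same statement holds with ``non-classical'' in place of ``classical'' throughout.
\end{theorem}

In particular, the algorithm runs in polynomial time when $\eps=1/\poly(n)$.

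The factor $n^3$ in the query bound is necessary. For some $c>0$, at most a $2^{-cn^3}$ fraction of the classical cubics have correlation above $2^{-cn}$ with any given one~\cite{BHL}. Hence, on a uniformly random cubic phase, an algorithm with $k$ queries reaches that correlation with probability at most $2^{k-cn^3}$.

The proof of Theorem~\ref{thm:main} uses no inverse theorem for the $U^4$-norm. Combining it with the theorem of Green and Peluse makes the latter algorithmic. In the next three corollaries $\eps\in(0,1/2]$, and each algorithm makes $n^3\poly(1/\eps)$ queries, runs in time $\poly(n,1/\eps)$ and succeeds with probability at least $2/3$.

\begin{corollary}[Algorithmic polynomial $U^4$-inverse theorem]\label{cor:inverse}
Given $f:\F_2^n\to[-1,1]$ with $\|f\|_{U^4}\ge\eps$, one can find a non-classical cubic $Q$ with $|\E_xf(x)e(Q(x))|\ge\eps^{O(1)}$.
\end{corollary}

Let $\dist$ denote the normalized Hamming distance.

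\begin{corollary}[Cubic Reed--Muller codes]\label{cor:RM}
Let $f:\F_2^n\to\F_2$, and let $\mathrm{opt}$ be its distance to the nearest polynomial of degree at most~$3$.
\begin{enumerate}
\item If $\mathrm{opt}\le1/2-\eps$, one can find a polynomial $p$ of degree at most~$3$ with $\dist(f,p)\le1/2-\eps^{O(1)}$.
\item For every $f$, one can find a Boolean circuit $H$ of size $\poly(n,1/\eps)$ with $\dist(f,H)\le\mathrm{opt}+\eps$.
\end{enumerate}
\end{corollary}

\begin{corollary}[Efficient cubic decomposition]\label{cor:decomp}
Given $f:\F_2^n\to[-1,1]$, one can find non-classical cubics $P_1,\dots,P_k$ and scalars $c_1,\dots,c_k$, with $k\le\poly(1/\eps)$ and $|c_i|\le1$, such that
\[
f=c_1e(P_1)+\dots+c_ke(P_k)+g+h,\qquad\|g\|_{U^4}\le\eps,\quad\|h\|_1\le\eps.
\]
\end{corollary}

\subsection{Cubic correlation and errors of low rank}

Suppose that $f$ correlates with $e(P)$. The derivative of $P$ in a direction $h$ is a quadratic, whose matrix $T(h)$ depends linearly on $h$. From $f$ one can compute an estimate $M(h)$ of $T(h)$. However, correlation determines a quadratic only up to terms of low rank. So the most one can ask is that
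\[
\rank\big(M(h)+T(h)\big)\le r\quad\text{for a $2^{-r}$ fraction of all $h$},
\]
where $r=O(\log(1/\eps))$. We cannot recognize these good directions, and $M$ need not agree exactly with any linear map on a large set. Even if the row and column spaces of an error were known, there would be $2^{r^2}$ possibilities for it, so guessing would take quasi-polynomial time.

Green and Peluse met errors of the same kind in proving that a suitable $T$ exists, and we take two ideas from their work. The first is that a sum of low-rank errors can be separated once the pairwise intersections of their row and column spaces lie in one small subspace. The second is a way to produce that subspace: all the subspaces contained in a set of size $N$ can be covered by $N^{O(1)}$ subspaces of dimension $O(\log N)$~\cite[Propositions~3.1 and~3.2]{GP}.

Their entropic proof of the covering theorem starts from the uniform distribution on the subspaces contained in the set, and there can be $N^{\Omega(\log N)}$ of these. We give a different proof that runs in polynomial time. We then give a local procedure that turns low-rank errors into exact agreement, modulo an explicit space of low-rank matrices. These are the two main new ingredients. The algorithm of~\cite{ADGG} is used as a black box.

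\subsection{Outline of the algorithm}

The algorithm has a constant number of stages, each of which succeeds with probability $2^{-O(r)}$. We repeat it $2^{O(r)}$ times and test only the final candidates.

Put $F=M+T$. If $h_1+h_2+h_3+h_4=0$, then $\sum_iM(h_i)=\sum_iF(h_i)$, so this \emph{syndrome} gives information on the errors alone. We use syndromes three times.

First we \emph{locate} the errors. With $h_3$ and $h_4$ fixed, the column space of the syndrome contains that of $F(h_1)$, apart from a small part that does not depend on $h_1$.

Next we \emph{cancel} them. A projection built from these column spaces extracts $F(h_1)$ from a second syndrome. The error that remains maps a fixed large subspace $K$ into a fixed small subspace $W$. We know neither $K$ nor $W$.

Finally we \emph{reveal} enough of $K$ and $W$, by applying the covering algorithm to a third round of syndromes. Modulo what has been revealed, the corrected oracle is exactly affine on a dense set, and algorithmic PFR applies.

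This recovers the third derivative of $P$ on a subspace of codimension $O(r)$. We symmetrize and integrate it, and are left with a quadratic problem. To keep the number of queries optimal, we decode each linear map through its transpose, for which a single batch of $n2^{O(r)}$ queries supplies an oracle.

\section{Preliminaries}

Write $G=\F_2^n$. Orthogonal complements refer to the standard dot product, and logarithms are in base~2. For an $n\times n$ matrix $X$, let $\col X$ be its image and let $\row X=(\ker X)^\perp$. For subspaces $K,W\le G$, define the linear space of matrices
\[
\Mcal(K,W)=\{X:\ XK\subseteq W\}.
\]
The \emph{size} of the pair $(K,W)$ is $\codim K+\dim W$. It bounds the rank of every matrix in $\Mcal(K,W)$. We identify a trilinear form $T$ on $G$ with the linear matrix-valued map given by $c\cdot T(a)b=T(a,b,c)$.

All implied constants are absolute, and ``probability $2^{-O(r)}$'' and ``density $2^{-O(r)}$'' denote lower bounds. Our algorithms receive an integer $r\ge1$. We call them \emph{efficient} if they run in time polynomial in $2^r$ and the ambient dimensions. We often apply a lemma with $r$ replaced by a constant multiple of itself. Arithmetic on values of $f$ has unit cost. A subroutine whose hypothesis fails is stopped at its stated time bound and returns a default value.

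By \emph{averaging} we mean the following fact: a random variable in $[0,1]$ with mean at least $\alpha$ is at least $\alpha/2$ with probability at least $\alpha/2$.

When a randomized procedure serves as an oracle, we store its answers. It then behaves as a random function that was sampled in advance. We may condition on this function when analyzing later stages, which use fresh randomness.

\subsection{Gowers norms and cubics}

Let $\Delta_af(x)=f(x+a)\overline{f(x)}$, let $\widehat f(\xi)=\E_xf(x)(-1)^{\xi\cdot x}$, and let $\langle f,g\rangle=\E_xf(x)\overline{g(x)}$. The Gowers norms are defined by
\[
\|f\|_{U^k}^{2^k}=\E_{x,a_1,\dots,a_k}\Delta_{a_1}\cdots\Delta_{a_k}f(x),
\]
and they satisfy $\|f\|_{U^k}\ge|\E f|$. Let $\|f\|_{u^k}$ be the maximum of $|\langle f,(-1)^p\rangle|$ over polynomials $p:G\to\F_2$ of degree less than $k$.

For $P:G\to\R/\Z$ put $D_aP(x)=P(x+a)-P(x)$, and note that $D_aD_a=-2D_a$. If $P$ is a non-classical cubic, then $D_aD_bD_cP$ is constant in $x$ and additive in each of $a,b,c$. It therefore equals $T_P(a,b,c)/2$ for a symmetric trilinear form $T_P$ over $\F_2$. The identity for $D_aD_a$ gives
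\begin{align}
T_P(a,a,b)&=T_P(a,b,b)&&\text{in general},\label{eq:nc}\\
T_P(a,a,b)&=0&&\text{if $P$ is classical}.\label{eq:cl}
\end{align}

Conversely, every symmetric trilinear form $T$ satisfying~\eqref{eq:nc} can be integrated (see~\cite{TZ,Tid}). View its coefficients $t_{ijk}$ and the coordinates $x_i$ as integers in $\{0,1\}$, and put
\begin{equation}\label{eq:integrate}
P(x)=\sum_{i<j<k}\frac{t_{ijk}x_ix_jx_k}{2}+\sum_{i<j}\frac{t_{iij}x_ix_j}{4}+\sum_i\frac{t_{iii}x_i}{8}\pmod1.
\end{equation}
The third derivative of $P$ in the coordinate directions $i,j,k$ is the constant $t_{ijk}/2$. Hence $P$ is a non-classical cubic with $T_P=T$. It is classical if $T$ satisfies~\eqref{eq:cl}.

\subsection{Results from additive combinatorics}

The \emph{energy} $E(S)$ of a set $S\subseteq G$ is the number of quadruples in $S^4$ with sum zero. Throughout, $\bh=(h_1,h_2,h_3,h_4)$ is a uniformly random quadruple in $G^4$ with sum zero. Any three of its entries are independent. If $A\subseteq G$ has density $\alpha$, then $\Pr[\bh\in A^4]\ge\alpha^4$ by the Cauchy--Schwarz inequality. For a map $\psi$ from $G$ to an $\F_2$-vector space, write
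\[
\partial\psi(\bh)=\psi(h_1)+\psi(h_2)+\psi(h_3)+\psi(h_4).
\]

We use two standard forms of the PFR theorem~\cite{GGMT}, combined with the Balog--Szemer\'edi--Gowers theorem~\cite{TV}.

\begin{theorem}[PFR]\label{thm:PFR}
Let $0<\alpha\le1/2$.
\begin{enumerate}
\item If $S\subseteq G$ is nonempty and $E(S)\ge\alpha|S|^3$, then some affine subspace of size at most $|S|$ contains at least $\alpha^{O(1)}|S|$ points of $S$.
\item If $A\subseteq G$ and $\psi:G\to\F_2^m$ satisfy $\Pr[\bh\in A^4,\ \partial\psi(\bh)=0]\ge\alpha$, then $\psi$ agrees with an affine map on at least $\alpha^{O(1)}|G|$ points of $A$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.3]{ADGG}}]\label{thm:ADGG}
Let $0<\alpha\le1/2$. Given query access to $g:G\to[-1,1]$ with $\|g\|_{u^3}\ge\alpha$, one can find a quadratic $q:G\to\F_2$ with $|\langle g,(-1)^q\rangle|\ge\alpha^{O(1)}$, with probability at least $1-\delta$ and in time $\poly(n,1/\alpha,\log(1/\delta))$.
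\end{theorem}

The next theorem is needed only for Corollaries~\ref{cor:inverse} and~\ref{cor:decomp}.

\begin{theorem}[{\cite[Theorem~1.1]{GP}}]\label{thm:GP}
Let $0<\alpha\le1/2$. If $f:G\to[-1,1]$ has $\|f\|_{U^4}\ge\alpha$, then $|\E_xf(x)e(P(x))|\ge\alpha^{O(1)}$ for some non-classical cubic $P$.
\end{theorem}

Quadratic correlation is known to control agreement with affine maps (compare~\cite{CBADG}). We include the short reduction.

\begin{lemma}\label{lem:affine}
Let $0<\alpha\le1/2$, and suppose we have query access to a set $A\subseteq G$ and a map $\varphi:A\to\F_2^m$. If $\varphi$ agrees with an affine map on $\alpha|G|$ points, then we can find an affine map that agrees with $\varphi$ on $\alpha^{O(1)}|G|$ points. This succeeds with probability at least $1-\delta$ and takes time $\poly(n,m,1/\alpha,\log(1/\delta))$.
\end{lemma}

\begin{proof}
Let $g(x,y)=1_A(x)(-1)^{\varphi(x)\cdot y}$. For an affine map $L$, the correlation of $g$ with $(-1)^{L(x)\cdot y}$ is the density of the set on which $\varphi=L$. So Theorem~\ref{thm:ADGG} finds a quadratic $q_1(x)+y\cdot Mx+q_2(y)$ whose phase has correlation at least $\eta=\alpha^{O(1)}$ with $g$.

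Put $u=(-1)^{q_2}$ and $p(v)=\Pr_x[x\in A,\ \varphi(x)=Mx+v]$. Averaging over $y$ first and using Parseval's identity gives
\[
\eta\le\sum_vp(v)|\widehat u(v)|\le\Big(\sum_vp(v)^2\Big)^{1/2}\le\max_vp(v)^{1/2}.
\]
Sampling values of $\varphi(x)+Mx$ now finds a vector $v$ with $p(v)\ge\eta^2/2$.
\end{proof}

\subsection{Linear Fourier analysis}

We need a standard non-adaptive form of the Goldreich--Levin algorithm, in which an error-correcting code keeps the number of queries linear in $n$.

\begin{lemma}\label{lem:GL}
There is an efficient randomized algorithm that queries $g:G\to[-1,1]$ at $n2^{O(r)}$ points, chosen independently of $g$, and outputs a vector. Every $\xi$ with $|\widehat g(\xi)|\ge2^{-r}$ is output with probability $2^{-O(r)}$.
\end{lemma}

\begin{proof}
Take an explicit linear code $\xi\mapsto(\xi\cdot w_i)_{i\le N}$ of length $N=O(n)$ that can be decoded in polynomial time from a constant fraction $\theta$ of errors~\cite{Jus}. Let $k$ be the least integer with $2^k\ge2^{2r+1}/\theta$. Choose uniform $x_0,\dots,x_k\in G$ and $t_0,\dots,t_k\in\F_2$. For $s\in\F_2^k$ put $x(s)=x_0+\sum_js_jx_j$ and $t(s)=t_0+\sum_js_jt_j$. Let $(-1)^{y_i}$ be the sign of $\E_sg(x(s)+w_i)(-1)^{t(s)}$, and decode the word $y$.

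With probability $2^{-k-1}$, independently of the $x_j$, we have $(-1)^{t(s)}=\sgn(\widehat g(\xi))(-1)^{\xi\cdot x(s)}$ for all $s$. Given this event, the terms of the $i$-th average are pairwise independent with mean $|\widehat g(\xi)|(-1)^{\xi\cdot w_i}$. By Chebyshev's inequality, $y_i\ne\xi\cdot w_i$ with probability at most $\theta/2$. By Markov's inequality, the decoder then returns $\xi$ with probability at least $1/2$.
\end{proof}

\section{The main algorithm}

This section proves the following decoding theorem. Section~\ref{sec:final} applies it to the form $T_P$.

\begin{theorem}[Decoding trilinear forms]\label{thm:trilinear}
There is an efficient randomized algorithm that makes $n^22^{O(r)}$ queries to a map $\varphi:G\times G\to G$ and outputs a trilinear form $T'$, with the following guarantee. Let $T$ be any trilinear form such that
\[
\Pr_{a,b}\big[\varphi(a,b)=T(a)b\big]\ge2^{-r}.
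\]
Then, with probability $2^{-O(r)}$, we have $T'=T$ on $V^3$ for some subspace $V$ of codimension $O(r)$.
\end{theorem}

Section~\ref{sec:linear} treats linear maps. Sections~\ref{sec:cover} and~\ref{sec:capture} give the covering algorithm and its consequences for random subspaces. Section~\ref{sec:errors} removes errors of low rank, and Section~\ref{sec:assemble} puts the parts together.

\subsection{Decoding linear maps}\label{sec:linear}

Lemma~\ref{lem:affine} may make many queries, and its output may be unrelated to the affine map we are after. The next lemma repairs both defects.

\begin{lemma}[Linear decoding]\label{lem:linear}
There is an efficient randomized algorithm that makes $n2^{O(r)}$ queries to $\varphi:G\to\F_2^m$ and outputs a linear map $\Lambda$, with the following guarantee. If $L$ is linear, $c\in\F_2^m$ and $\Pr_x[\varphi(x)=Lx+c]\ge2^{-r}$, then $\rank(\Lambda+L)=O(r)$ with probability $2^{-O(r)}$.
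\end{lemma}

\begin{proof}
For $\zeta\in\F_2^m$ let $g_\zeta(x)=(-1)^{\zeta\cdot\varphi(x)}$. Then
\[
\E_\zeta|\widehat{g_\zeta}(L^\tr\zeta)|\ge\E_{\zeta,x}(-1)^{\zeta\cdot(\varphi(x)+Lx+c)}\ge2^{-r}.
\]
So $|\widehat{g_\zeta}(L^\tr\zeta)|\ge2^{-r-1}$ for at least a $2^{-r-1}$ fraction of all $\zeta$.

Make the random choices of Lemma~\ref{lem:GL} once, with parameter $r+1$, and query $\varphi$ at the resulting points. Let $\varphi^*(\zeta)$ be the output on $g_\zeta$ for these choices. We can evaluate $\varphi^*$ anywhere without further queries. By averaging, there is a known $\sigma=2^{-O(r)}$ such that, with probability $2^{-O(r)}$, the set $S=\{\zeta:\varphi^*(\zeta)=L^\tr\zeta\}$ has density at least $2\sigma$. Assume that it does.

Let $\eta=\sigma^{O(1)}$ be the agreement that Lemma~\ref{lem:affine} guarantees for $\alpha=\sigma$, and let $J=\lceil1/\eta\rceil+1$. Start with $A=\F_2^m$ and repeat the following $J$ times. Apply Lemma~\ref{lem:affine} to $\varphi^*|_A$ with $\delta=1/(2J)$, and remove from $A$ the points where the returned map agrees with $\varphi^*$. Membership in $A$ remains efficiently decidable.

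With probability at least $1/2$, every round in which $S\cap A$ has density at least $\sigma$ removes a set of density at least $\eta$. This cannot happen $J$ times, so a subset of $S$ of density at least $\sigma$ is removed in total. One of the $J$ affine maps therefore agrees with $L^\tr$ on a set of density at least $\sigma/J$. Its linear part differs from $L^\tr$ by a map of rank at most $\log(J/\sigma)=O(r)$. Choose one of the $J$ maps at random and output the transpose of its linear part.
\end{proof}

\subsection{Covering the subspaces of a small set}\label{sec:cover}

The next result is an algorithmic version of~\cite[Proposition~3.2]{GP}.

\begin{theorem}[Subspace covering]\label{thm:cover}
There is a randomized algorithm that is given $N\ge2$ and the elements of a set $B\subseteq G$ with $|B|\le N$, runs in time $\poly(n,N)$ and outputs a subspace $W$ of dimension $O(\log N)$. For every subspace $Y\subseteq B$,
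\[
\Pr[Y\subseteq W]\ge N^{-O(1)}.
\]
\end{theorem}

We first show how to find one structured piece of a set with large energy.

\begin{lemma}\label{lem:piece}
There is a constant $C_1\ge1$ such that the following holds. Let $2\le K\le N$, and let $S\subseteq G$ be an explicit set with $|S|\le N$ and $E(S)\ge N^3/K$. In time $\poly(n,N)$, and with probability at least $1-1/(2N)$, we can find an affine subspace of size at most $N$ that contains at least $NK^{-C_1}$ points of $S$.
\end{lemma}

\begin{proof}
We have $|S|^3\ge E(S)\ge N^3/K$. By Theorem~\ref{thm:PFR}(1), there is an affine subspace $H$ of size $2^m\le N$ such that $S'=S\cap H$ has size at least $N/K'$, where $K'=K^{O(1)}$. In particular $N2^{-m}\le K'$.

Guess $m$, and choose a uniformly random linear map $\pi:G\to\F_2^m$. It is injective on $H$ with probability at least $1/4$. For $s\in S'$, let $d(s)$ count the points of $S$ with the same image as $s$. Then $\E\,d(s)\le1+N2^{-m}\le2K'$. So with probability at least $1/8$, the map $\pi$ is injective on $H$ and $\sum_{s\in S'}d(s)\le16K'|S'|$.

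For each $u\in\pi(S)$, let $\varphi(u)$ be a uniformly random point of $S\cap\pi^{-1}(u)$. For $\pi$ as above, the expected number of points at which $\varphi$ equals the affine map $(\pi|_H)^{-1}$ is
\[
\sum_{s\in S'}\frac1{d(s)}\ge\frac{|S'|}{16K'}\ge\frac{2^m}{16K'^2}.
\]
By averaging and Lemma~\ref{lem:affine}, with probability $K^{-O(1)}$ we find an affine map that agrees with $\varphi$ at $K^{-O(1)}2^m$ points. Since $\varphi$ is injective, the image of this map contains $NK^{-O(1)}$ points of $S$. We can check this by counting, so $\poly(N)$ repetitions suffice.
\end{proof}

If $z$ lies in a subspace $Y\subseteq B$, then $Y\subseteq B\cap(B+z)$. The key point is that, for all but a few $z$, this intersection is small modulo a subspace that we can compute.

\begin{lemma}\label{lem:shrink}
There are constants $c>0$ and $N_0$ such that the following holds. Let $N\ge N_0$ and let $B\subseteq G$ be an explicit set with $|B|\le N$. In time $\poly(n,N)$, and with probability at least $1/2$, we can compute:
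\begin{itemize}
\item a set $B^*\subseteq B$ with $|B^*|\le N^{1-c}$;
\item for each $z\in B\setminus B^*$, a subspace $H(z)$ of size at most $N$ such that the image of $B\cap(B+z)$ in $G/H(z)$ has size at most $N^{1-c}$.
\end{itemize}
Otherwise the algorithm reports failure.
\end{lemma}

\begin{proof}
Let $\kappa=1/(8C_1)$. While the remaining part of $B$ has energy at least $N^{3-\kappa}$, apply Lemma~\ref{lem:piece} with $K=N^\kappa$ and remove the piece it finds. Each piece has at least $N^{7/8}$ points. With probability at least $1/2$ we obtain a partition
\[
B=B_0\cup B_1\cup\dots\cup B_t,\qquad t\le N^{1/8},\qquad E(B_0)<N^{3-\kappa},
\]
in which each $B_i$ with $i\ge1$ lies in a coset of a known subspace $H_i$ of size at most $N$.

Call $(z,y)\in B^2$ an \emph{edge} if $z+y\in B$. An edge is \emph{bad} if $z$ or $y$ lies in $B_0$, or if $z\in B_i$ and $y\in B_j$ with $i,j\ge1$ and $|H_i\cap H_j|\le N^{1/2}$.

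We count the bad edges. Let $\rho(w)$ be the number of ways to write $w=z+y$ with $z\in B_0$ and $y\in B$. Two applications of the Cauchy--Schwarz inequality show that the number of edges with $z\in B_0$ is
\[
\sum_{w\in B}\rho(w)\le N^{1/2}\Big(\sum_w\rho(w)^2\Big)^{1/2}\le N^{1/2}\big(E(B_0)E(B)\big)^{1/4}\le N^{2-\kappa/4}.
\]
The same bound holds for edges with $y\in B_0$. For $i,j\ge1$, each $w\in B$ has at most $|H_i\cap H_j|$ representations in $B_i+B_j$. So there are at most $t^2N^{3/2}\le N^{7/4}$ other bad edges, and at most $3N^{2-\kappa/4}$ in total.

Let $B^*$ be the set of $z$ that are the first entry of more than $N^{1-\kappa/8}$ bad edges. Then $|B^*|\le3N^{1-\kappa/8}$.

Now fix $z\in B\setminus B^*$. The set $B\cap(B+z)$ consists of those $y$ for which $(z,y)$ is an edge. If $z\in B_0$, all these edges are bad, and we take $H(z)=\{0\}$. If $z\in B_i$ with $i\ge1$, take $H(z)=H_i$. An edge $(z,y)$ that is not bad has $y\in B_j$ for some $j\ge1$ with $|H_i\cap H_j|>N^{1/2}$. The image of such a piece $B_j$ in $G/H_i$ has size at most $|H_j|/|H_i\cap H_j|\le N^{1/2}$. In both cases, the image of $B\cap(B+z)$ has size at most
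\[
N^{1-\kappa/8}+tN^{1/2}\le2N^{1-\kappa/8}.
\]
The lemma follows with $c=\kappa/16$ and $N_0$ large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
If $N<N_0$, output $\vspan(B)$. Otherwise apply Lemma~\ref{lem:shrink}, and then take one of the following steps, each with probability $1/2$:
\begin{enumerate}
\item Recurse on $B^*$, with bound $N^{1-c}$.
\item Choose $z\in B\setminus B^*$ uniformly. Recurse on the image of $B\cap(B+z)$ in $G/H(z)$, with bound $N^{1-c}$, and output the preimage of the result.
\end{enumerate}
If the lemma reports failure, or there is no $z$ to choose, output $\{0\}$.

Let $Y\subseteq B$ be a subspace. If $Y\subseteq B^*$, then step~(1) keeps $Y$ inside the new set. Otherwise there is a $z\in Y\setminus B^*$, and for this $z$ step~(2) keeps the image of $Y$ inside the new set. So one level of the recursion retains $Y$ with probability at least $1/(4N)$. It adds at most $\log N$ to the dimension of the output.

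The successive bounds $N_1=N,N_2,\dots$ satisfy $\sum_j\log N_j\le c^{-1}\log N$. Hence $\dim W\le c^{-1}\log N+N_0$. Also, $Y\subseteq W$ with probability at least $\prod_j(4N_j)^{-1}\ge N^{-O(1)}$, where the product is over the levels with $N_j\ge N_0$.
\end{proof}

\subsection{Capturing hidden subspaces}\label{sec:capture}

The following deduction parallels that of~\cite[Proposition~3.1]{GP}. For our purposes, it is important that the algorithm needs no access to $Z'$ or to the event $\Ecal$.

\begin{lemma}[Capturing intersections]\label{lem:capture}
Let $Z$ and $Z'$ be independent random subspaces of $G$ of dimension at most $r$. Let $\Ecal$ be an event on the same probability space with $\Pr[\Ecal]\ge2^{-r}$. There is an efficient algorithm that takes $2^{O(r)}$ independent samples of $Z$ and outputs a subspace $W$ of dimension $O(r)$. With probability $2^{-O(r)}$, this subspace satisfies
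\begin{equation}\label{eq:capture}
\Pr\big[\Ecal\text{ and }Z\cap Z'\subseteq W\big]\ge2^{-O(r)}.
\end{equation}
In particular, such a subspace exists whether or not $Z$ can be sampled efficiently.
\end{lemma}

\begin{proof}
Let $B$ be the union of $t=2^{2r+1}$ samples of $Z$, drawn independently of $Z$, $Z'$ and $\Ecal$. Apply Theorem~\ref{thm:cover} to $B$ with $N=2^{3r+1}$.

If a vector lies in $Z$ with probability $p$, then it lies in $Z\setminus B$ with probability $p(1-p)^t\le1/t$. Condition on $Z'$ and take a union bound over its elements. This gives $\Pr[Z\cap Z'\not\subseteq B]\le2^r/t=2^{-r-1}$. So with probability at least $2^{-r-1}$, the event $\Ecal$ holds and $Z\cap Z'$ is a subspace contained in $B$. Given this, $W$ contains $Z\cap Z'$ with probability $2^{-O(r)}$. Averaging gives~\eqref{eq:capture}.
\end{proof}

In our applications the dimension bounds may hold only on $\Ecal$. We then tacitly replace $Z$ or $Z'$ by $\{0\}$ whenever its dimension is too large. This preserves independence and changes nothing on $\Ecal$.

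\begin{lemma}[Revealing a matrix space]\label{lem:reveal}
Let $X$ be a random $n\times n$ matrix and let $(K,W)$ be a fixed pair of size at most $r$. Suppose that $X\in\Mcal(K,W)$ on an event $\Ecal$ with $\Pr[\Ecal]\ge2^{-r}$. There is an efficient algorithm that uses only $2^{O(r)}$ independent samples of $X$ and outputs a pair $(K',W')$ of size $O(r)$. With probability $2^{-O(r)}$, this pair satisfies
\[
\Pr\big[\Ecal\text{ and }X\in\Mcal(K',W')\big]\ge2^{-O(r)}.
\]
\end{lemma}

\begin{proof}
On $\Ecal$ we have $\rank X\le r$. Apply Lemma~\ref{lem:capture} to $\col X$ and the constant subspace $W$, and call the output $W'$. Apply it again to $\row X$ and $K^\perp$, with the event that $\Ecal$ holds and $\col X\cap W\subseteq W'$. Let $K'$ be the orthogonal complement of the second output. With probability $2^{-O(r)}$, the event
\[
\Ecal,\qquad\col X\cap W\subseteq W',\qquad\row X\cap K^\perp\subseteq K'^\perp
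\]
has probability $2^{-O(r)}$. The last inclusion says that $K'\subseteq\ker X+K$. So on this event, $XK'\subseteq XK\subseteq\col X\cap W\subseteq W'$.
\end{proof}

\subsection{Removing errors of low rank}\label{sec:errors}

\begin{theorem}[Decoding in the rank metric]\label{thm:rank}
There is an efficient randomized algorithm that makes $n2^{O(r)}$ queries to a map $M:G\to\F_2^{n\times n}$ and outputs a trilinear form $T'$, with the following guarantee. Let $T$ be any trilinear form such that the set
\[
A=\{h\in G:\ \rank(M(h)+T(h))\le r\}
\]
has density at least $2^{-r}$. Then, with probability $2^{-O(r)}$, we have $T'=T$ on $V^3$ for some subspace $V$ of codimension $O(r)$.
\end{theorem}

For the rest of this subsection, fix $M$, $T$ and $A$ as in the theorem, and put $F=M+T$. Since $T$ is linear, we have $\partial M=\partial F$. For $b,b'\in G$ write
\[
\bh_{b,b'}(h)=(h,\ h+b+b',\ b,\ b').
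\]
When $h,b,b'$ are independent and uniform, this quadruple is distributed as $\bh$.

\subsubsection{Locating the errors}

Choose $b,b'\in G$ uniformly and define
\[
U(h)=\col\partial M\big(\bh_{b,b'}(h)\big),
\]
except that $U(h)=\{0\}$ if this space has dimension above $4r$. Computing $U(h)$ takes four queries to $M$.

\begin{lemma}\label{lem:locate}
With probability $2^{-O(r)}$ over $b$ and $b'$, there are a pair $(K_1,W_1)$ of size $O(r)$ and a set $A_1\subseteq A$ of density $2^{-O(r)}$ in $G$ such that
\begin{equation}\label{eq:locate}
F(h)K_1\subseteq U(h)+W_1\qquad\text{for all }h\in A_1.
\end{equation}
\end{lemma}

\begin{proof}
The spaces $\row F(h_1)$ and $\row F(h_2)$ are independent, and $\Pr[\bh\in A^4]\ge2^{-4r}$. By the existence statement in Lemma~\ref{lem:capture}, there is a subspace $K_1$ of codimension $O(r)$ for which the event
\[
\bh\in A^4,\qquad\row F(h_1)\cap\row F(h_2)\subseteq K_1^\perp
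\]
has probability $2^{-O(r)}$.

On this event, $K_1\subseteq\ker F(h_1)+\ker F(h_2)$. Write $x\in K_1$ as $x_1+x_2$ with $F(h_i)x_i=0$. Then
\[
F(h_1)x=F(h_1)x_2=\partial M(\bh)x_2+\big(F(h_3)+F(h_4)\big)x_2.
\]
Moreover, $\rank\partial M(\bh)\le4r$.

Let $A_1$ be the set of $h$ for which $\bh_{b,b'}(h)$ lies in the event. By averaging, it has density $2^{-O(r)}$ with probability $2^{-O(r)}$. In that case $b,b'\in A$, so $W_1=\col(F(b)+F(b'))$ has dimension at most $2r$. The last display gives~\eqref{eq:locate}.
\end{proof}

\subsubsection{Cancelling the errors}

Assume now that $U$ satisfies the conclusion of Lemma~\ref{lem:locate}. The algorithm does not know $K_1$, $W_1$ or $A_1$.

\begin{lemma}\label{lem:cancel}
Using $2^{O(r)}$ queries to $M$, we can efficiently construct an oracle $M':G\to\F_2^{n\times n}$, each value of which costs $O(1)$ queries to $M$ and $\poly(n)$ time. With probability $2^{-O(r)}$, there is a pair $(K_2,W_2)$ of size $O(r)$ such that the set
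\[
A_2=\{h\in G:\ M'(h)+T(h)\in\Mcal(K_2,W_2)\}
\]
has density $2^{-O(r)}$.
\end{lemma}

\begin{proof}
We first find the part of $W_1$ that shows up in syndromes. We can sample the random subspace
\[
Z=\col\partial M(\bh)+U(h_1)+U(h_2),
\]
and it has dimension at most $12r$ when $\bh\in A_1^4$. Apply the algorithm of Lemma~\ref{lem:capture}, with $Z'=W_1$, to compute a subspace $W^*$ of dimension $O(r)$. With probability $2^{-O(r)}$, the event
\begin{equation}\label{eq:ev1}
\bh\in A_1^4,\qquad Z\cap W_1\subseteq W^*
\end{equation}
has probability $2^{-O(r)}$. Fix such a $W^*$.

Since $h_1$ and $h_2$ are independent, the existence statement in Lemma~\ref{lem:capture} gives a subspace $W_2$ of dimension $O(r)$ such that~\eqref{eq:ev1} and
\begin{equation}\label{eq:ev2}
\big(U(h_1)+W_1\big)\cap\big(U(h_2)+W_1+W^*\big)\subseteq W_2
\end{equation}
hold together with probability $2^{-O(r)}$.

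For each $\bh$, Gaussian elimination gives a linear map $\Pi_\bh:G\to U(h_1)$ such that
\begin{equation}\label{eq:proj}
y+\Pi_\bh y\in U(h_2)+W^*\qquad\text{for all }y\in U(h_1)+U(h_2)+W^*.
\end{equation}
Indeed, extend a basis of $U(h_2)+W^*$ by vectors of $U(h_1)$ to a basis of the sum, and then to a basis of $G$. Let $\Pi_\bh$ fix the vectors added from $U(h_1)$ and kill the others.

Suppose that $\bh$ satisfies~\eqref{eq:ev1} and~\eqref{eq:ev2}. Let $x\in K_1\cap\ker F(h_3)\cap\ker F(h_4)$, and put
\[
y=\partial M(\bh)x=F(h_1)x+F(h_2)x.
\]
By~\eqref{eq:locate}, we can write $y=u_1+u_2+w$ with $u_i\in U(h_i)$ and $w\in W_1$. Then $w\in Z\cap W_1\subseteq W^*$, so~\eqref{eq:proj} applies to $y$. Consider the identity
\[
F(h_1)x+\Pi_\bh y=F(h_2)x+(y+\Pi_\bh y).
\]
Its left side lies in $U(h_1)+W_1$, and its right side lies in $U(h_2)+W_1+W^*$. By~\eqref{eq:ev2}, both sides lie in $W_2$. We have shown that
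\begin{equation}\label{eq:cancelled}
F(h_1)+\Pi_\bh\,\partial M(\bh)\in\Mcal\big(K_1\cap\ker F(h_3)\cap\ker F(h_4),\ W_2\big).
\end{equation}

Now choose fresh uniform $d,d'\in G$ and define
\[
M'(h)=M(h)+\Pi_\bh\,\partial M(\bh),\qquad\text{where }\bh=\bh_{d,d'}(h).
\]
By averaging, with probability $2^{-O(r)}$ over $d$ and $d'$, this quadruple satisfies~\eqref{eq:ev1} and~\eqref{eq:ev2} for a $2^{-O(r)}$ fraction of all $h$. In that case $d,d'\in A$, so $K_2=K_1\cap\ker F(d)\cap\ker F(d')$ has codimension $O(r)$. By~\eqref{eq:cancelled}, all these $h$ lie in $A_2$.
\end{proof}

\subsubsection{Reaching exact agreement}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Construct $M'$, and assume that Lemmas~\ref{lem:locate} and~\ref{lem:cancel} both succeed. If $\bh\in A_2^4$, then $\partial M'(\bh)\in\Mcal(K_2,W_2)$, because this is a linear space and $\partial T=0$. Apply Lemma~\ref{lem:reveal} to $X=\partial M'(\bh)$. With probability $2^{-O(r)}$, it returns a pair $(K_3,W_3)$ of size $O(r)$ such that $\Ncal=\Mcal(K_3,W_3)$ satisfies
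\[
\Pr\big[\bh\in A_2^4,\ \partial M'(\bh)\in\Ncal\big]\ge2^{-O(r)}.
\]

Let $\pi:\F_2^{n\times n}\to\F_2^{n\times n}/\Ncal$ be the quotient map, which we can compute. By Theorem~\ref{thm:PFR}(2), the map $\pi\circ M'$ agrees with an affine map on a set $A_3\subseteq A_2$ of density $2^{-O(r)}$ in $G$. Let $L$ be the linear part of this affine map. Apply Lemma~\ref{lem:linear} to $\pi\circ M'$. With probability $2^{-O(r)}$, it returns a linear map $\Lambda$ with $\rank(\Lambda+L)=O(r)$. Output any linear map $T':G\to\F_2^{n\times n}$ with $\pi\circ T'=\Lambda$.

For $h,h'\in A_3$ we have $L(h+h')=\pi(M'(h)+M'(h'))$. Since $A_3\subseteq A_2$, linearity gives
\[
La+\pi(T(a))\in\pi\big(\Mcal(K_2,W_2)\big)\qquad\text{for all }a\in\vspan(A_3+A_3).
\]
The subspace $V_0=\vspan(A_3+A_3)\cap\ker(\Lambda+L)$ has codimension $O(r)$. For $a\in V_0$ we get
\[
T'(a)+T(a)\in\Mcal(K_2,W_2)+\Ncal\subseteq\Mcal(K_2\cap K_3,\ W_2+W_3).
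\]
Hence $T'=T$ on $V^3$, where $V=V_0\cap K_2\cap K_3\cap(W_2+W_3)^\perp$.

There is a constant number of stages, and each succeeds with probability $2^{-O(r)}$ given the earlier ones. The last stage makes $n2^{O(r)}$ queries to $M$, and the others make $2^{O(r)}$.
\end{proof}

\subsection{Decoding trilinear forms}\label{sec:assemble}

\begin{proof}[Proof of Theorem~\ref{thm:trilinear}]
Let $M(a)$ be the output of Lemma~\ref{lem:linear} on the map $\varphi(a,\cdot)$, with parameter $r+1$. For at least a $2^{-r-1}$ fraction of all $a$, this map agrees with $T(a)$ on at least a $2^{-r-1}$ fraction of its inputs. For each such $a$, we have $\rank(M(a)+T(a))=O(r)$ with probability $2^{-O(r)}$.

By averaging, with probability $2^{-O(r)}$ the oracle $M$ satisfies the hypothesis of Theorem~\ref{thm:rank} with a parameter $O(r)$. Apply that theorem. It makes $n2^{O(r)}$ queries to $M$, and each of them costs $n2^{O(r)}$ queries to $\varphi$.
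\end{proof}

\section{Proving the main results}\label{sec:final}

To integrate the form given by Theorem~\ref{thm:trilinear}, we must first restore the symmetries of $T_P$. Symmetrization is a standard part of inverse theorems~\cite{Sam,GM,Tid}. Here Lemma~\ref{lem:reveal} makes it efficient.

\begin{lemma}[Integration]\label{lem:symm}
Let $P$ be an unknown non-classical cubic. Suppose we are given a trilinear form $T'$ that equals $T_P$ on $V^3$, for an unknown subspace $V$ of codimension at most $r$. We can efficiently compute a non-classical cubic $P'$ such that, with probability $2^{-O(r)}$, we have $T_{P'}=T_P$ on $V'^3$ for some subspace $V'$ of codimension $O(r)$. If $P$ is known to be classical, then $P'$ can be taken classical.
\end{lemma}

\begin{proof}
Let $S$ be either of the forms
\[
T'(a,b,c)+T'(b,a,c),\qquad T'(a,b,c)+T'(a,c,b).
\]
It vanishes on $V^3$, so $S(a)\in\Mcal(V,V^\perp)$ for $a\in V$. Apply Lemma~\ref{lem:reveal} to $X=S(a)$ with $a$ uniform in $G$. With probability $2^{-O(r)}$, we get a pair $(K,W)$ of size $O(r)$ such that the subspace $\{a:S(a)\in\Mcal(K,W)\}$ has codimension $O(r)$. We can compute this subspace by linear algebra. The form $S$ vanishes when all three arguments lie in its intersection with $K\cap W^\perp$.

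Doing this for both forms gives an explicit subspace $V_1$ of codimension $O(r)$ on which $T'$ is symmetric. On $V_1$, define
\[
\beta(a,b)=\begin{cases}T'(a,a,b)&\text{in the classical case},\\T'(a,a,b)+T'(a,b,b)&\text{otherwise}.\end{cases}
\]
This form is bilinear, because $T'$ is symmetric on $V_1$ and the characteristic is~2. By~\eqref{eq:nc} and~\eqref{eq:cl}, it vanishes on $(V\cap V_1)^2$, so its rank is at most $2r$. Its left kernel $V_2\le V_1$ therefore has codimension $O(r)$ in $G$.

Let $\rho$ be a linear projection of $G$ onto $V_2$. The form $T'(\rho a,\rho b,\rho c)$ is symmetric and satisfies~\eqref{eq:nc}, and in the classical case it satisfies~\eqref{eq:cl}. Let $P'$ be its integral~\eqref{eq:integrate}, and take $V'=V\cap V_2$.
\end{proof}

\begin{lemma}[Lowering the degree]\label{lem:lower}
Let $g:G\to\mathbb C$ and $R:G\to\R/\Z$ satisfy $|\E_xg(x)e(R(x))|\ge\alpha$. Let $V$ be a subspace of codimension $k$, and let $j\in\{2,3\}$. If all $j$-th derivatives of $R$ in directions from $V$ vanish, then $\|g\|_{u^j}\ge2^{-k-1}\alpha$.
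\end{lemma}

\begin{proof}
For $a,b\in V$ we have $D_aD_b(2R)=-D_aD_aD_bR=0$. On each coset of $V$, the map $2R$ is therefore a constant plus a homomorphism into $\frac12\Z/\Z$. So $G$ is partitioned into affine subspaces of codimension at most $k+1$ on which $2R$ is constant.

On one of them, say $H$, we have $|\E_{x\in H}g(x)e(R(x))|\ge\alpha$. On $H$, the function $e(R)$ is a constant multiple of $(-1)^q$ for a polynomial $q$ of degree less than $j$, which we extend to $G$. Then $|\E\,g1_H(-1)^q|\ge2^{-k-1}\alpha$. The lemma follows because $1_H$ is an average of signed characters.
\end{proof}

We also need a quadratic algorithm that makes few queries.

\begin{lemma}\label{lem:quad}
Let $g:G\to[-1,1]$ satisfy $\|g\|_{u^3}\ge2^{-r}$. There is an efficient algorithm that makes $n^22^{O(r)}$ queries to $g$ and, with probability $2^{-O(r)}$, outputs a quadratic whose phase has correlation $2^{-O(r)}$ with $g$.
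\end{lemma}

\begin{proof}
Let $q$ attain $\|g\|_{u^3}$, and let $B$ be the alternating matrix of its second derivative. Then
\[
\E_a|\widehat{\Delta_ag}(Ba)|^2=\|g(-1)^q\|_{U^2}^4\ge2^{-4r}.
\]
Let $\varphi(a)$ be the output of Lemma~\ref{lem:GL} on $\Delta_ag$, with parameter $2r+1$. By averaging, with probability $2^{-O(r)}$ we have $\Pr_a[\varphi(a)=Ba]\ge2^{-O(r)}$. Lemma~\ref{lem:linear} then gives, with probability $2^{-O(r)}$, a matrix $\Lambda$ with $\rank(\Lambda+B)=O(r)$.

Since $B$ is symmetric, $\Lambda+\Lambda^\tr$ has rank $O(r)$. On its kernel, the map $x\mapsto x\cdot\Lambda x$ is linear. Let $V$ be the kernel of that linear map, and let $\rho$ be a projection onto $V$. The matrix $B'=\rho^\tr\Lambda\rho$ is alternating. Put $q'(x)=\sum_{i<j}B'_{ij}x_ix_j$.

The second derivatives of $q+q'$ vanish in directions from $V\cap\ker(\Lambda+B)$, which has codimension $O(r)$. By Lemma~\ref{lem:lower}, the function $g(-1)^{q'}$ has a Fourier coefficient of size $2^{-O(r)}$. Lemma~\ref{lem:GL} finds its frequency $\xi$ with probability $2^{-O(r)}$. Output $q'(x)+\xi\cdot x$.
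\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $r=\lceil\log(1/\eps)\rceil$. One trial of the algorithm runs as follows, with a suitable parameter $O(r)$ in each step.
\begin{enumerate}
\item Define the oracle $\varphi(a,b)$ to be the output of Lemma~\ref{lem:GL} on $\Delta_a\Delta_bf$.
\item Apply Theorem~\ref{thm:trilinear} to $\varphi$, obtaining a form $T'$.
\item Apply Lemma~\ref{lem:symm} to $T'$, obtaining a cubic $P'$.
\item Let $g$ be the real or the imaginary part of $fe(P')$, chosen at random. Apply Lemma~\ref{lem:quad} to $g$, obtaining a quadratic $q$. Return $Q=P'+q/2$.
\end{enumerate}
A trial is efficient and makes $n^32^{O(r)}$ queries to $f$. In the classical case, $Q$ is classical.

The function $\Delta_a\Delta_be(P)$ is a unimodular constant times the character with frequency $T_P(a)b$. Hence
\[
\E_{a,b}\big|\widehat{\Delta_a\Delta_bf}\big(T_P(a)b\big)\big|^2=\|fe(P)\|_{U^3}^8\ge\eps^8.
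\]
So this Fourier coefficient has size at least $\eps^4/2$ for at least an $\eps^8/2$ fraction of the pairs $(a,b)$. By Lemma~\ref{lem:GL} and averaging, with probability $2^{-O(r)}$ we have $\Pr_{a,b}[\varphi(a,b)=T_P(a)b]\ge2^{-O(r)}$.

Given this, steps~(2) and~(3) both succeed with probability $2^{-O(r)}$. The third derivatives of $P-P'$ then vanish in directions from a subspace of codimension $O(r)$. Lemma~\ref{lem:lower}, applied to $fe(P')$ and $R=P-P'$, gives $\|fe(P')\|_{u^3}\ge2^{-O(r)}$. The real or the imaginary part has at least half of this norm. So with probability $2^{-O(r)}$, step~(4) gives
\[
|\E\,fe(Q)|\ge|\E\,g(-1)^q|\ge\eta,
\]
for a known $\eta=2^{-O(r)}$.

Run $2^{O(r)}\log(1/\delta)$ independent trials, so that one of them succeeds with probability at least $1-\delta/2$. Estimate all the resulting correlations on a common sample of $2^{O(r)}\log(1/\delta)$ points. By Hoeffding's inequality, all estimates are within $\eta/4$ of the truth with probability at least $1-\delta/2$. Output the candidate whose estimate is largest in modulus. Its correlation is at least $\eta/2\ge\eps^{O(1)}$.
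\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inverse}]
By Theorem~\ref{thm:GP}, the function $f$ has correlation $\eps^{O(1)}$ with a non-classical cubic phase. Apply the non-classical case of Theorem~\ref{thm:main}. The failure probability can be made $\delta$ at the cost of a factor $O(\log(1/\delta))$ in the number of queries.
\end{proof}

The other two corollaries follow from known boosting arguments, due to Feldman~\cite{Fel} and Kalai and Kanade~\cite{KK} for learning, and to Tulsiani and Wolf~\cite{TW} for decompositions. We give the details for completeness. Each proof has $\poly(1/\eps)$ rounds. We choose the failure probabilities so that all calls and estimates succeed together with probability at least $2/3$.

\begin{proof}[Proof of Corollary~\ref{cor:RM}]
Put $g=(-1)^f$, so that $\langle g,(-1)^p\rangle=1-2\dist(f,p)$. For part~(1), apply Theorem~\ref{thm:main} to $g$, estimate the sign of the correlation, and add $1$ to the polynomial if the sign is negative.

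For part~(2), choose $\eta=\eps^{O(1)}$ with $3\eta\le\min\{\eps,2(\eps/2)^C\}$. We maintain a function $s:G\to[-1,1]$, initially zero, and set $\sgn0=1$. In each round, apply Theorem~\ref{thm:main} to $(g-s)/2$ with parameter $\eps/2$, obtaining a polynomial $p$. Estimate $\langle g-s,u\rangle$ to within $\eta$ for each
\[
u\in\{(-1)^p,\ -(-1)^p,\ -\sgn s\}.
\]
If some estimate is at least $2\eta$, replace $s$ by the truncation of $s+\eta u$ to $[-1,1]$. Otherwise stop.

Each update lowers $\|g-s\|_2^2$ by at least $\eta^2$, so there are at most $\eta^{-2}$ updates. When we stop, all three inner products are below $3\eta$. Hence $\|g-s\|_{u^4}<\eps$ and $\langle g-s,\sgn s\rangle>-\eps$. For every polynomial $q$ of degree at most~3,
\[
\langle g,\sgn s\rangle\ge\E|s|-\eps\ge\langle s,(-1)^q\rangle-\eps\ge\langle g,(-1)^q\rangle-2\eps.
\]
Define $H$ by $(-1)^H=\sgn s$. The list of updates gives a circuit for $H$ of size $\poly(n,1/\eps)$.
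\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:decomp}]
Let $B=1+1/\eps$, and write $[t]$ for the truncation of $t$ to $[-B,B]$. We maintain a real function $s$, initially zero. In each round, apply Corollary~\ref{cor:inverse} to $(f-[s])/(B+1)$ with parameter $\eps/(B+1)$, obtaining a cubic $P$.

There is an $\eta=\eps^{O(1)}\le1$ with the following property. If $\|f-[s]\|_{U^4}\ge\eps$, then one of the four functions $u=\pm\operatorname{Re}e(P),\pm\operatorname{Im}e(P)$ satisfies $\langle f-[s],u\rangle\ge3\eta$. Estimate these four inner products to within $\eta$. If some estimate is at least $2\eta$, replace $s$ by $s+\eta u$. Otherwise stop.

Let $\Psi(t)=\int_0^t[v]\,dv$ and $\Phi(s)=\E_x\big(\Psi(s(x))-f(x)s(x)\big)$. Then $\Phi(0)=0$. Since $\Psi'$ is 1-Lipschitz, each update lowers $\Phi$ by at least $\eta^2/2$. On the other hand, $\Psi(t)-|t|\ge(B-1)|t-[t]|-1/2$ for all $t$, so
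\[
0\ge\Phi(s)\ge(B-1)\big\|s-[s]\big\|_1-\tfrac12.
\]
Thus there are at most $\eta^{-2}$ updates, and $\|s-[s]\|_1\le\eps/2$ throughout. At the end, $s$ is a combination of at most $2\eta^{-2}$ phases $e(\pm P)$, with coefficients of modulus $\eta/2$. Take $g=f-[s]$ and $h=[s]-s$.
\end{proof}

We close with two limitations. First, Theorem~\ref{thm:main} loses a power of the correlation, as does the quadratic algorithm of~\cite{ADGG}. An additive guarantee like that of~\cite{BC} is obtained here only for the circuit in Corollary~\ref{cor:RM}. Second, we do not treat degree four or higher. There the errors are tensors of low partition rank, whose factors are themselves defined only up to low rank. Extending our method seems to require a version of Theorem~\ref{thm:cover} that tolerates such perturbations.

\begin{thebibliography}{CBADG26}

\bibitem[ADGG26]{ADGG} S.~Arunachalam, A.~Dutt, S.~Grewal and A.~Gupte. Marton's conjecture in polynomial time. arXiv:2609.20771, 2026.

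\bibitem[BC25]{BC} J.~Bri\"et and D.~Castro-Silva. A near-optimal quadratic Goldreich--Levin algorithm. arXiv:2505.13134, 2025.

\bibitem[BHL12]{BHL} I.~Ben-Eliezer, R.~Hod and S.~Lovett. Random low-degree polynomials are hard to approximate. \emph{Computational Complexity} 21, 2012.

\bibitem[BRTW14]{BRTW} E.~Ben-Sasson, N.~Ron-Zewi, M.~Tulsiani and J.~Wolf. Sampling-based proofs of almost-periodicity results and algorithmic applications. In \emph{ICALP}, 2014.

\bibitem[CBADG26]{CBADG} D.~Castro-Silva, J.~Bri\"et, S.~Arunachalam, A.~Dutt and T.~Gur. An algorithmic polynomial Freiman--Ruzsa theorem. arXiv:2604.04547, 2026.

\bibitem[Fel10]{Fel} V.~Feldman. Distribution-specific agnostic boosting. In \emph{Innovations in Computer Science}, 2010.

\bibitem[GGMT25]{GGMT} W.~T. Gowers, B.~Green, F.~Manners and T.~Tao. On a conjecture of Marton. \emph{Annals of Mathematics} 201, 2025.

\bibitem[GL89]{GL} O.~Goldreich and L.~A. Levin. A hard-core predicate for all one-way functions. In \emph{STOC}, 1989.

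\bibitem[GM17]{GM} W.~T. Gowers and L.~Mili\'cevi\'c. A quantitative inverse theorem for the $U^4$ norm over finite fields. arXiv:1712.00241, 2017.

\bibitem[GP26]{GP} B.~Green and S.~Peluse. A polynomial inverse theorem for the $U^4(\mathbf F_p^n)$-norm. arXiv:2612.13906, 2026.

\bibitem[Jus72]{Jus} J.~Justesen. A class of constructive asymptotically good algebraic codes. \emph{IEEE Transactions on Information Theory} 18, 1972.

\bibitem[KK09]{KK} A.~T. Kalai and V.~Kanade. Potential-based agnostic boosting. In \emph{NIPS}, 2009.

\bibitem[KLT23]{KLT} D.~Kim, A.~Li and J.~Tidor. Cubic Goldreich--Levin. In \emph{SODA}, 2023.

\bibitem[Mil24]{Mil} L.~Mili\'cevi\'c. Quasipolynomial inverse theorem for the $\mathsf U^4(\mathbb F_p^n)$ norm. arXiv:2410.08966, 2024.

\bibitem[Sam07]{Sam} A.~Samorodnitsky. Low-degree tests at large distances. In \emph{STOC}, 2007.

\bibitem[Tid22]{Tid} J.~Tidor. Quantitative bounds for the $U^4$-inverse theorem over low characteristic finite fields. \emph{Discrete Analysis}, 2022.

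\bibitem[TV06]{TV} T.~Tao and V.~H. Vu. \emph{Additive Combinatorics}. Cambridge University Press, 2006.

\bibitem[TW14]{TW} M.~Tulsiani and J.~Wolf. Quadratic Goldreich--Levin theorems. \emph{SIAM Journal on Computing} 43, 2014.

\bibitem[TZ12]{TZ} T.~Tao and T.~Ziegler. The inverse conjecture for the Gowers norm over finite fields in low characteristic. \emph{Annals of Combinatorics} 16, 2012.

\end{thebibliography}
\end{document}
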